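\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\G}{\mathbf{G}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

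\title{A uniform Ax-Kochen theorem in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Ax-Kochen theorem in which the degree of a field extension takes the place of the prime: Given $d_1,\dots,d_r$, there is a bound $B$ such that forms of these degrees in more than $\sum d_i^2$ variables, over any $p$-adic field and for any $p$, have a common non-trivial zero in every extension of degree at least $B$. As a consequence, Kartas' perfectoid analogue of the Ax-Kochen theorem holds for systems of forms and without any auxiliary extension.
\end{abstract}

\maketitle

\section{Introduction}
Recall that a field is $C_2(d)$ if every form over it of degree $e\leq d$ in more than $e^2$ variables has a non-trivial zero, and that it is $C_2$ if this holds for all $d$. For a system of forms of degrees $d_1,\dots,d_r$, the corresponding condition on the number of variables is $n>\sum d_i^2$. By a \textit{$p$-adic field} we mean a finite extension of $\Q_p$.

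\subsection*{Ax-Kochen theorems}
Artin expected $p$-adic fields to be $C_2$. Terjanian \cite{Ter} found a counterexample over $\Q_2$, and by Alemu \cite{Ale} there is one over every $p$-adic field. In any given degree, however, the counterexamples disappear as $p$ grows \cite{AK}:
\begin{Theorem}[Ax-Kochen]
Given $d$, the field $\Q_p$ is $C_2(d)$ for all but finitely many $p$.
\end{Theorem}
For fixed $p$, a large residue field is known to be enough in some special cases, such as degrees $7$ and $11$ (Laxton-Lewis \cite{LL}) and systems of quadratic forms (Heath-Brown \cite{HB}). Kartas \cite{Kar} recently showed that high ramification can be used in every degree:
\begin{Theorem}[Kartas]
Given $p$ and $d$, one can find a finite totally ramified extension $E/\Q_p$ for which all untilts of $\F_p(\!(t^{1/p^{\infty}})\!)$ containing $E$ are $C_2(d)$.
\end{Theorem}
His proof compares the untilt with a tame field by means of \cite{JK}; see \cite{GK} for further transfer principles of this kind. It needs ramification of two specific sorts. The field must be perfectoid, and it must contain a large part $E$ of a maximal totally ramified extension of $\Q_p$. Kartas leaves open whether $E$ can be dropped, and asks whether some finite extension of $\Q_p$ is $C_2(d)$.

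\subsection*{Main results}
We show that no particular kind of ramification is needed. Any extension will do once its degree exceeds a bound which is independent of the prime, the base field and the forms.

\begin{thm}\label{main}
For all $d_1,\dots,d_r\geq 1$, there exists $B\in\N$ with the following property. Let $p$ be any prime, $K$ a $p$-adic field with residue field $\F_q$, and $L/K$ a finite extension with
$$q^{[L:K]}\geq B.$$
Then any forms over $K$ of degrees $d_1,\dots,d_r$ in $n>\sum d_i^2$ variables have a common non-trivial zero over $L$.
\end{thm}

The case $L=K=\Q_p$ is the Ax-Kochen theorem, and the case $L=K$ with $q$ large answers the question of Kartas. The main point is the opposite case, where $q$ is small, $K$ is arbitrarily ramified, and $L/K$ is totally ramified, tamely or wildly. For instance, a form over one layer of the tower $\Q_p(p^{1/p^j})$ acquires a zero a bounded number of layers higher up, the bound depending only on its degree. Passing to the limit removes $E$ from Kartas' theorem:

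\begin{cor}\label{untilts}
Let $L$ be a characteristic $0$ untilt of $\F_q(\!(t^{1/p^{\infty}})\!)$ or an infinite algebraic extension of $\Q_p$. Then any forms over $L$ of degrees $d_1,\dots,d_r$ in $n>\sum d_i^2$ variables have a common non-trivial zero. In particular, $L$ is $C_2$.
\end{cor}

The bound on $n$ in Theorem \ref{main} is sharp, and $B$ must depend on the degrees (Remark \ref{sharp}). We give no explicit value for $B$. We also do not prove the stronger statement that all but finitely many $p$-adic fields are themselves $C_2(d)$; see Question \ref{open}.

Theorem \ref{main} rests on the construction of an approximate zero over an unramified, usually transcendental, extension whose residue field is under uniform control. A vector is \textit{primitive} if its entries are integral and one of them is a unit.

\begin{thm}\label{point}
Let $K$ be a $p$-adic field with uniformizer $\pi$ and residue field $k$. Let $f_1,\dots,f_r\in\Oo_K[X_1,\dots,X_n]$ be forms of degrees $d_1,\dots,d_r$ with $n>\sum d_i^2$, and let $c\geq 1$. There exist a complete DVR $\Oo'\supseteq\Oo_K$ with uniformizer $\pi$ and a primitive $\xi\in\Oo'^n$ such that $f_i(\xi)\equiv 0 \bmod \pi^c$ for all $i$ and the following holds.

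Let $G_1,\dots,G_h\in\pi^{-c}\Oo_K[X_1,\dots,X_n]$ be forms of the same degree $m\geq1$ such that the $G_l(\xi)$ lie in $\Oo'$ and have $k$-linearly independent residues. Let $E\subseteq\PP^{h-1}_k$ be the Zariski closure of the point given by these residues. Then:
\begin{enumerate}[label=(\roman*)]
\item $h<2\,(16n^2m)^{\dim E}$.
\item $E$ is geometrically integral, and every projective $k$-variety which receives a rational map from $E$ has a $k$-point.
\end{enumerate}
\end{thm}

In residue characteristic $0$, Colliot-Th\'el\`ene \cite{CT} obtained geometrically integral components of multiplicity one for hypersurfaces in the $C_2$ range. He used Koll\'ar's solution of Ax's conjecture \cite{Kol}, which was refined by Hogadi-Xu \cite{HX}. The papers \cite{Kol,HX} work with minimal log canonical centers, and we take this idea from them. The vanishing theorems on which they rely are replaced here by dimension counts.

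\subsection*{Leitfaden}
We outline the argument for a single form $f$ of degree $d$.
\subsubsection*{Step 1: Colliding arcs}
As in Ein-Lazarsfeld-Musta\c{t}\u{a} \cite{ELM}, we measure singularities by codimensions of sets of arcs. Our arcs are polynomials in a variable $z$ whose coefficients are Witt vectors. We look for the cheapest way to make $f$ vanish modulo $\pi^{dM+c}$ to high order in $z$, for $M$ large. A count in the style of Lang \cite{Lan}, which is where $n>d^2$ is used, shows that optimal arcs are not centered at $0$ modulo $\pi^M$. Two optimal families of arcs can be merged by letting their base points collide, as in the fusion construction of Beilinson-Drinfeld \cite{BD}. Merging a family with its conjugates gives Galois invariance.
\subsubsection*{Step 2: An extremal center}
We then shrink the center for as long as this can be done cheaply, which produces $\xi$. If Theorem \ref{point}(i) failed, there would be many sections of high multiplicity at a general point of $E$, as in Nadel's boundedness argument \cite{Nad}, and we could shrink further. For (ii), we collide arcs through two general points of $E$. This leaves behind a chain of rational curves joining the points, so that Esnault's method \cite{Esn} gives rational points.
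\subsubsection*{Step 3: Specialization}
In an ultraproduct of counterexamples, (i) implies that the field generated by $\xi$ has no transcendence defect. By Kuhlmann's stability theorem \cite{Kuh} and Hensel's Lemma, it is then enough to specialize its residue field, which (ii) allows us to do.

\subsection*{Organization of the paper}
In \S\ref{arcs}, we set up the calculus of arcs. In \S\ref{bound}, we introduce the functions to be optimized. Theorem \ref{point} is proved in \S\ref{extremal}, and Theorem \ref{main} and Corollary \ref{untilts} are proved in \S\ref{transfer}.

\section{Arcs over Witt vectors}\label{arcs}
Until the end of \S\ref{extremal}, we fix a $p$-adic field $K$ with uniformizer $\pi$ and residue field $k=\F_q$. Unless stated otherwise, forms are in $X_1,\dots,X_n$ and have positive degree.

\subsection{Digits and cylinders}
For a perfect $k$-algebra $R$, put $\W(R)=W(R)\otimes_{W(k)}\Oo_K$. Each element of $\W(R)$ is uniquely a sum $\sum_{j\geq0}[a_j]\pi^j$, and we call the $a_j\in R$ its \textit{digits}. Multiplication by $[\lambda]$ multiplies all digits by $\lambda$. The $j$-th digit of a sum or product is a \textit{perfect polynomial}, i.e., one with exponents in $\N[1/p]$, in the digits of index at most $j$. Some $p$-power of a perfect polynomial is a polynomial, so the usual dimension theory applies to equations and maps given by perfect polynomials.

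Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$, and let $A=\W(\Omega)$. An \textit{arc} is an element of $A[z]^n$. We identify $J_D=(A[z]/(\pi^D,z^D))^n$ with an affine space over $\Omega$, using the digits of the coefficients as coordinates.

\begin{definition}
A \textit{cylinder} $C$ of level $D$ is the set of arcs lying over an irreducible closed cone $C_D\subseteq J_D$. We write $a(C)$ for the codimension of $C_D$.
\end{definition}
The level can be increased without changing $a(C)$. Topological terms applied to $C$ refer to $C_D$ for large $D$. Every cylinder contains $0$.

For $y\in A[1/\pi][z]$, the \textit{polar part} of $y$ is its class modulo $A[z]$. Let $\ord(y)\in\N\cup\{\infty\}$ be the order of vanishing at $z=0$ of the polar part. For a form $G$ over $A[1/\pi]$, put
$$\ord_x(G)=\ord(G(x)),\qquad \ord_C(G)=\min_{x\in C}\ord_x(G).$$
The condition $\ord_x(G)\geq j$ defines a closed cone. When it holds, $G(x)$ has a \textit{residual jet} $\overline{G}(x)\in\Omega[z]/(z^j)$, which vanishes if and only if $\ord_x(G/\pi)\geq j$. Since evaluation at $z=1$ maps $C$ onto $A^n$, the number $\ord_C(G)$ is finite unless $G$ has coefficients in $A$.

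Substituting $z=[\zeta]$ gives a ring map $A[z]\to\W(\Omega[\zeta^{1/p^\infty}])$. If $v_\zeta$ is the $\zeta$-adic valuation, then for $y\in A[z]$ we have
\begin{equation}\label{digits}
\ord(y/\pi^\gamma)=\min_{j<\gamma}\ v_\zeta\bigl(\text{$j$-th digit of }y([\zeta])\bigr).
\end{equation}
To see this, factor the largest possible power of $z$ out of $y \bmod \pi^\gamma$ and set $\zeta=0$.

Let $\Aa$ be the countable ring of perfect polynomials over $k$ in the digits of a vector of length $n$. For $g\in\Aa$, put
$$v_C(g)=\inf_{x\in C}v_\zeta\bigl(g(x([\zeta]))\bigr)\in[0,\infty].$$
On arcs of bounded degree, $v_\zeta(g(x([\zeta])))<t$ is an open condition. As $C$ is irreducible, it follows that $v_C(gg')=v_C(g)+v_C(g')$. Thus $v_C$ is a semivaluation. If $G$ is a form over $K$, its digits of negative index are finitely many elements of $\Aa$, which we call its \textit{polar digits}. By \eqref{digits}, $\ord_C(G)$ is the minimum of $v_C$ on them.

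\subsection{Division and fusion}

\begin{lem}\label{division}
Suppose that all arcs in a cylinder $C$ vanish modulo $(\pi^M,z^\omega)$. Then there is a cylinder $C'$ with $z^\omega C'\subseteq C$ and $a(C')\leq a(C)-nM\omega$.
\end{lem}
\begin{proof}
Take a level $D\geq M,\omega$. The subspace $z^\omega J_D$ has codimension $nD\omega$, and its intersection with $C_D$ is cut out in $C_D$ by $n(D-M)\omega$ equations. An irreducible component of the intersection therefore has codimension at most $a(C)-nM\omega$ in $z^\omega J_D$. Let $C'$ be its preimage under multiplication by $z^\omega$.
\end{proof}

\begin{lem}\label{fusion}
For cylinders $C,C'$, there is a cylinder $C''$ with $a(C'')=a(C)+a(C')$ and
$$\ord_{C''}(G)\geq\ord_C(G)+\ord_{C'}(G)$$
for all forms $G$ over $A[1/\pi]$.
\end{lem}
\begin{proof}
Let $D$ be a common level. For $D'\geq D$, let $P_{D'}$ be the affine space of arcs of degree $<2D'$ taken modulo $\pi^{D'}$. Let $\Ff_{D'}\subseteq\Omega\times P_{D'}$ be the closure of
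\begin{equation}\label{family}
\{(\tau,x):\ \tau\neq0,\ x(z)\in C,\ x(z+[\tau])\in C'\}.
\end{equation}
For $D'=D$, the Chinese remainder theorem identifies \eqref{family} with $\Omega^\times\times C_D\times C'_D$. So $\Ff_D$ is irreducible of codimension $a(C)+a(C')$. Its fiber over $\tau=0$ is a cone containing $0$, of pure codimension $a(C)+a(C')$ in $P_D$. Choose an irreducible component of this fiber. Let $C''$ consist of the arcs whose class modulo $(\pi^D,z^{2D})$ lies in it.

Reduction modulo $(\pi^D,z^D(z-[\tau])^D)$ makes $\Omega\times P_{D'}$ a trivial affine space bundle over $\Omega\times P_D$. The preimage of $\Ff_D$ is irreducible, and hence equals $\Ff_{D'}$. Now let $j\leq\ord_C(G)$ and $j'\leq\ord_{C'}(G)$ be finite, and take $D'$ so large that $\pi^{D'}G$ has coefficients in $A$. On \eqref{family}, the polar part of $G(x)$ is divisible by $z^j(z-[\tau])^{j'}$. This is a closed condition, so it holds on $\Ff_{D'}$. Setting $\tau=0$, we get $\ord_x(G)\geq j+j'$ for all $x\in C''$ of degree $<2D'$. As $D'$ is arbitrary, we are done.
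\end{proof}
We call $C''$ a \textit{fusion} of $C$ and $C'$.

\subsection{Charts}
The next two lemmas allow us to pass between cylinders and maps from polydiscs. They are forms of N\'eron smoothening (\S 3 \cite{BLR}) and of the change of variables formula. We write $w$ for a finite tuple of variables. For a power series in $w$ with coefficients in $A[1/\pi][z]$, we let $\ord$ be the minimum of $\ord$ on its coefficients.

\begin{lem}\label{chart}
Let $C$ be a cylinder and $\mathcal{G}$ a finite set of forms over $A[1/\pi]$. There is $\Psi\in (A[z][\![w]\!])^n$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\ord(G(\Psi))=\ord_{\Psi(0)}(G)=\ord_C(G)$ for all $G\in\mathcal{G}$.
\item The partial derivatives of $\Psi$ at $w=0$ generate an $A[z]$-submodule of $A[z]^n$ of colength at most $a(C)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a level $D$ exceeding all finite values $\ord_C(G)$ for $G\in\mathcal G$. Let $\Uu_0=\mathbb{A}^{s}_A$, with $s=nD$, be the space of arcs of degree $<D$, and let $C_0=C\cap\Uu_0(A)$.

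Let $\Uu$ be a smooth affine $A$-scheme with irreducible special fiber $\overline{\Uu}$ and \'etale coordinates $u_1,\dots,u_s$. The digits of the $u_l$ identify $\Uu(A/\pi^j)$ with $\overline{\Uu}(\Omega)\times\Omega^{s(j-1)}$. The resulting topology is that of the Greenberg transform and does not depend on the coordinates. So we may speak of closed subsets of $\Uu(A)$ defined modulo a power of $\pi$, and of their codimensions.

Suppose we have such a scheme $\Uu_i$ and such a subset $C_i$, which is irreducible. Let $Z\subseteq\overline{\Uu}_i$ be the closure of the image of $C_i$, and suppose that it has codimension $e_i>0$. After shrinking $\Uu_i$ around the generic point of $Z$, choose \'etale coordinates in which $Z$ is given by $u_1=\dots=u_{e_i}=0$. Define $\Uu_{i+1}\to\Uu_i$ by adjoining $u_1/\pi,\dots,u_{e_i}/\pi$. This scheme is smooth, with special fiber $Z\times\mathbb{A}^{e_i}$. Its $A$-points are those of $\Uu_i$ which reduce into $Z$. In coordinates, this identification shifts the digits of $u_1,\dots,u_{e_i}$. Hence $C_i$ becomes an irreducible closed subset $C_{i+1}\subseteq\Uu_{i+1}(A)$ whose codimension is smaller by $e_i$.

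The process stops at some $\Uu=\Uu_i$ such that $C_i$ has dense image in $\overline{\Uu}$. The Jacobian determinant of $\Uu\to\Uu_0$ has valuation $e_0+\dots+e_{i-1}\leq a(C)$, and $C_i$ is identified with a dense open subset of $C_0$. A function in $\Oo(\Uu)[1/\pi]$ either lies in $\Oo(\Uu)$, or is non-integral at every $A$-point above some dense open subset of $\overline{\Uu}$. Apply this to the coefficient of $z^j$ in $G(x)$. The first case occurs for $j<\ord_C(G)$, and the second for $j=\ord_C(G)$.

Expanding $\Uu\to\Uu_0$ in \'etale coordinates at an $A$-point with general reduction therefore gives a series satisfying (i). Adding $z^Dw'$, for $n$ new variables $w'$, preserves (i) and gives (ii).
\end{proof}

\begin{lem}\label{image}
Let $\Psi\in A[z][w]^n$ and $D\geq N$. Let $e$ be the colength in $(A[z]/(\pi^N,z^D))^n$ of the submodule generated by the partial derivatives of $\Psi$ at $w=0$. Consider the arcs $[\lambda]\Psi(w)+\pi^Nx$, with $\lambda\in\Omega$ and with $w,x$ having entries in $A[z]$. Their closure in $J_D$ defines a cylinder $C$ with $a(C)\leq e$.
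\end{lem}
\begin{proof}
The closure is an irreducible cone. Regard $(w,x)\mapsto\Psi(w)+\pi^Nx \bmod z^D$ as a polynomial map between free $A$-modules of finite rank. Restricting it to a suitable direct summand, we obtain $\Theta:A^s\to A^s$, with $s=nD$, whose Jacobian determinant has valuation $e$ at $0$. It suffices to show that, for large $j$, some fiber of $\Theta\bmod\pi^j$ has a component of dimension at most $e$.

Since $\Theta$ is generically finite over $A[1/\pi]$, there are non-zero polynomials $P_l$ over $A$ with $P_l(u_l,\Theta(u))=0$, for $l=1,\dots,s$. Choose $u^0\in\pi^{e+1}A^s$ such that no $P_l(T,\Theta(u^0))$ is the zero polynomial. If $\Theta(u)\equiv\Theta(u^0)\bmod\pi^j$, then $P_l(u_l,\Theta(u^0))\equiv0\bmod\pi^j$. For large $j$, this leaves finitely many possibilities for $u\bmod\pi^{e+1}$. So the part of the fiber where $u\equiv u^0\bmod\pi^{e+1}$ is open in the fiber.

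Let $J$ be the Jacobian matrix at $u^0$, and write $\Theta(u^0+y)-\Theta(u^0)=J\theta(y)$. As $\pi^eJ^{-1}$ is integral, $\theta$ is an isometry of $\pi^{e+1}A^s$ into itself. It therefore maps our open part of the fiber injectively into the kernel of $J\bmod\pi^j$, which has dimension at most $e$.
\end{proof}

\section{Boundaries and their places}\label{bound}

\subsection{Boundaries}
A \textit{tuple} of degree $m$ is a finite sequence $\G=(G_1,\dots,G_h)$ of forms of degree $m$ over $K$. For $b\in\Omega^h$, put $G_b=\sum[b_l]G_l$ and
$$o_C(b)=\min\{\ord_C(G_1),\dots,\ord_C(G_h),\ord_C(G_b/\pi)\}.$$
Thus $o_C(b)\geq j$ says that the residual jets $\overline{G}_l(x)$ are defined modulo $z^j$ on $C$ and satisfy $\sum b_l\overline{G}_l(x)=0$. In particular, $o_C$ defines a filtration of $\Omega^h$ by subspaces. Set
$$S_{\G}(C)=\max\ \frac1h\bigl(o_C(b^{(1)})+\dots+o_C(b^{(h)})\bigr),$$
the maximum being over all bases of $\Omega^h$. Any basis adapted to the filtration attains it. This is modelled on the basis type divisors of Fujita-Odaka \cite{FO}. For a single form $G$, we have $S_G(C)=\ord_C(G/\pi)$.

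\begin{definition}
A \textit{boundary} is a function $\phi$ on cylinders built from finitely many of the $S_{\G}$ by sums, minima and multiplication by positive reals. Its \textit{degree} is the least $\beta\geq0$ such that
$$\phi(C)\leq\phi(C')+\beta\omega\quad\text{whenever }z^\omega C'\subseteq C .$$
\end{definition}
If $\G$ has degree $m$, then $\deg S_{\G}\leq m$. The degree of a sum is at most the sum of the degrees, and the degree of a minimum is at most their maximum. Taking $\omega=0$, we see that a boundary can only increase on passing to a smaller cylinder. The group $\Aut(\Omega/k)$ acts on cylinders, preserving codimensions and all boundaries.

\begin{lem}\label{super}
If $C''$ is a fusion of $C$ and $C'$, then $\phi(C'')\geq\phi(C)+\phi(C')$ for every boundary $\phi$.
\end{lem}
\begin{proof}
It is enough to treat $\phi=S_{\G}$. We have $o_{C''}\geq o_C+o_{C'}$. As in \cite{AZ,Zhu}, we conclude by choosing a basis adapted to both filtrations $o_C$ and $o_{C'}$.
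\end{proof}

\subsection{Places}
\begin{definition}
A boundary $\phi$ is \textit{normalized} if $\phi(C)\leq a(C)$ for all $C$ and the supremum of $\phi(C)/a(C)$ over cylinders with $a(C)>0$ is $1$. In that case, a sequence of cylinders $(C_i)$ is \textit{optimal} if $a(C_i)\to\infty$ and $\phi(C_i)/a(C_i)\to1$. A \textit{place} of $\phi$ is a pointwise limit
$$\nu=\lim_i\ v_{C_i}/a(C_i):\Aa\to[0,\infty]$$
along an optimal sequence.
\end{definition}
Optimal sequences exist, since we can fuse a cylinder with itself. As $\Aa$ is countable, each of them has a subsequence defining a place.

The \textit{center} of $\nu$ is the prime ideal $\{g:\nu(g)>0\}$. Its residue field $\kappa_\nu$ is perfect, and there is a tautological point $\xi_\nu\in\W(\kappa_\nu)^n$. For a form $G$ over $K$, we have
\begin{equation}\label{center}
G(\xi_\nu)\text{ is integral}\iff\lim_i\ \ord_{C_i}(G)/a(C_i)>0 .
\end{equation}
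We use two compactness statements, both proved by extracting a subsequence from a sequence of counterexamples:
\begin{enumerate}[label=(C\arabic*)]
\item If $\nu(g)>0$ for all places $\nu$, then there is $\varepsilon>0$ such that $v_C(g)\geq\varepsilon a(C)$ whenever $a(C)\geq1/\varepsilon$ and $\phi(C)\geq(1-\varepsilon)a(C)$.
\item If $G(\xi_\nu)$ is non-integral for all places $\nu$, then $\ord_{C_i}(G)=o(a(C_i))$ along every optimal sequence.
\end{enumerate}
For the rest of this section, $\phi$ is a normalized boundary.

\begin{lem}\label{nontrivial}
If $\deg\phi<nM$, then $\xi_\nu\not\equiv0\bmod\pi^M$ for every place $\nu$.
\end{lem}
\begin{proof}
Otherwise there is an optimal sequence $(C_i)$ whose arcs vanish modulo $(\pi^M,z^{\omega_i})$, with $\liminf\omega_i/a(C_i)>0$. For $C_i'$ as in Lemma \ref{division}, we get
$$\phi(C_i)-\omega_i\deg\phi\leq\phi(C_i')\leq a(C_i')\leq a(C_i)-nM\omega_i,$$
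contradicting optimality.
\end{proof}

\begin{lem}\label{descent}
Suppose that $\liminf S_{\G}(C_i)/a(C_i)>0$ along some optimal sequence. Then there are a place $\nu$ and a non-zero $b\in k^h$ such that $G_b(\xi_\nu)/\pi$ is integral.
\end{lem}
\begin{proof}
Let $\sigma$ be the $q$-Frobenius of $\Omega$. Choose a non-zero $b_i\in\Omega^h$ with $o_{C_i}(b_i)\geq S_{\G}(C_i)$. Let $C_i^*$ be an iterated fusion of $C_i,\sigma C_i,\dots,\sigma^{h-1}C_i$. By Lemma \ref{super}, the sequence $(C_i^*)$ is optimal. We have $o_{C_i^*}\geq S_{\G}(C_i)$ on the span of $b_i,\sigma b_i,\dots,\sigma^{h-1}b_i$. This span is $\sigma$-stable, so its reduced echelon basis lies in $k^h$. Since $k^h$ is finite, we conclude by passing to a subsequence and using \eqref{center}.
\end{proof}

\begin{lem}\label{perturb}
Let $\G$ be a tuple of degree $m$ and let $\beta>0$. Suppose that for every $\theta>0$ there is a cylinder $C$ with
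\begin{equation}\label{cheap}
a(C)<\phi(C)+\min\{\beta S_{\G}(C),\theta\phi(C)\}.
\end{equation}
Let $I\subseteq\Aa$ be a finite set on which all places of $\phi$ are positive. Then there is a normalized boundary $\phi'$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\deg\phi'\leq\deg\phi+\beta m$.
\item All places of $\phi'$ are positive on $I$.
\item $\liminf S_{\G}(C_i)/a(C_i)>0$ along every optimal sequence for $\phi'$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\psi=\phi+\min\{\beta S_{\G},\theta\phi\}$ and $\Lambda=\sup\psi(C)/a(C)$, so that $1<\Lambda\leq1+\theta$. Let $\phi'=\psi/\Lambda$. Then (i) holds as soon as $\theta\deg\phi\leq\beta m$. Along an optimal sequence for $\phi'$, we have
$$\liminf\frac{\phi(C_i)}{a(C_i)}\geq\frac1{1+\theta},\qquad \liminf\frac{\beta S_{\G}(C_i)}{a(C_i)}\geq\Lambda-1 .$$
The second inequality gives (iii). By (C1), the first gives (ii) for small $\theta$.
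\end{proof}

\begin{rem}\label{free}
Suppose that $G(\xi_\nu)/\pi$ is integral for one place $\nu$ of $\phi$. Then Lemma \ref{perturb} applies to the single form $G$, for every $\beta>0$, and makes $G/\pi$ integral at all places of $\phi'$.
\end{rem}

\subsection{Arcs through a generic point}
The center of a place is defined asymptotically, and the points $x(0)$ for $x\in C_i$ could all be much more special. The following result repairs this. The idea is to replace $C_i$ by a chart of bounded degree, whose coefficients can then be moved using quantifier elimination.

\begin{prop}\label{generic}
Let $\nu$ be a place of $\phi$ and $\G$ a tuple such that $\G(\xi_\nu)$ is integral with non-zero residue. Let $E\subseteq\PP^{h-1}_k$ be the closure of that residue. Then there exist $y\in\Omega^h$ representing a point above the generic point of $E$, a real $\rho>0$, an optimal sequence $(C_i')$, and arcs $x_i'\in C_i'$ such that
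$$\ord\bigl((G_l(x_i')-[y_l])/\pi\bigr)\geq\rho\,a(C_i')\qquad(l=1,\dots,h).$$
\end{prop}
\begin{proof}
Let $(C_i)$ be an optimal sequence defining $\nu$ and put $a_i=a(C_i)$. Fix a non-principal ultrafilter $U$ on $\N$.

\textit{Charts.} Let $b$ denote a choice of basis for each of the functions $S$ from which $\phi$ is built. It determines a list of forms $H_1^b,\dots,H_e^b$, whose coefficients are fixed $K$-linear combinations of $1$ and the Teichm\"uller lifts of the entries of $b$. We have
$$\phi(C)=\max_b F\bigl(\ord_C(H^b_1),\dots,\ord_C(H^b_e)\bigr)$$
for a fixed continuous, monotone, positively homogeneous function $F$ on $[0,\infty]^e$. Let $b_i$ attain the maximum for $C_i$. Fix $N$ such that all $\pi^NH_j^b$ and $\pi^{N-1}G_l$ have integral coefficients.

For a homogeneous $P\in k[Y_1,\dots,Y_h]$, let $\widetilde P$ be its lift with Teichm\"uller coefficients. Enumerate the forms $G_l$ and $\widetilde P(\G)/\pi$. Apply Lemma \ref{chart} to $C_i$, with $\mathcal{G}$ consisting of the $H_j^{b_i}$ and the first $i$ forms of this list. We get a series $\Psi_i$, and put $x_i=\Psi_i(0)$.

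Let $T\subseteq A[z]^n$ be generated by $\pi^NA[z]^n$ and the partial derivatives of $\Psi_i$ at $0$. For $0\leq s<N$, let $T_s=\{\overline u:\pi^su\in T\}\subseteq\Omega[z]^n$. The colengths of the $T_s$ add up to that of $T$. Lift a basis of $T_s$ to vectors $u_{s1},\dots,u_{sn}$ with $\pi^su_{sl}\in T$. After an $A[z]$-linear substitution and a change modulo $\pi^N$ of the linear terms, we may assume that $\Psi_i$ has the shape
\begin{equation}\label{shape}
x+\sum_{s,l}\pi^su_{sl}w_{sl}+\sum_{|\alpha|\geq2}c_\alpha w^\alpha
\end{equation}
in $nN$ variables, with $x=x_i$. We still have $\ord(H_j^{b_i}(\Psi_i))\geq\ord_{C_i}(H^{b_i}_j)$. Moreover,
$$\Delta=\prod_s\det(\overline u_{s1},\dots,\overline u_{sn})$$
vanishes to order at most $a_i$ at $z=0$.

Let $\varepsilon>0$ be rational. Choose rationals $0\leq t_j\leq\lim_U\ord_{C_i}(H_j^{b_i})/a_i$ with $F(t_1,\dots,t_e)\geq1-\varepsilon$. In \eqref{shape}, replace $w$ by $z^{\lceil\varepsilon a_i\rceil}w$ and discard the terms of degree greater than $1+\max t_j/\varepsilon$ in $w$. This gives polynomial maps $\Psi_i^\varepsilon$, of degree bounded independently of $i$, with $\Psi_i^\varepsilon(0)=x_i$.

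\textit{Passing to the limit.} Let $\Omega'$ be an algebraic closure of $\Omega(\zeta)$, with a valuation extending $v_\zeta$. Consider the sequences $(u_i)$ in $\Omega'$ for which
$$v((u_i))=\lim_Uv_\zeta(u_i)/a_i>-\infty,$$
modulo those for which the limit is $+\infty$. They form an algebraically closed field $\Omega''$, on which $v$ is a non-trivial real valuation. It contains the ultrapower $\Omega_U$ as a trivially valued subfield. Choose a maximal trivially valued subfield containing $\Omega_U$. It maps onto the residue field of $\Omega''$, and we identify the two.

Taking digits after the substitution $z=[\zeta]$, the $x_i$ define a point $\mathbf{x}\in\W(\Oo_{\Omega''})^n$. By \eqref{digits}, \eqref{center} and Lemma \ref{chart}(i), a form in our list is integral at the reduction of $\mathbf x$ exactly when it is integral at $\xi_\nu$. So $\G$ is integral at the reduction of $\mathbf{x}$, and its residue $y$ there represents a point above the generic point of $E$. The polar digits of $(G_l(\mathbf x)-[y_l])/\pi$ have positive valuation, say at least $2\rho$ with $\rho>0$ rational. Neither $y$ nor $\rho$ depends on $\varepsilon$.

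Let $b=(b_i)$, a tuple in $\Omega_U$. The maps $\Psi_i^\varepsilon$ show that the following holds in $\Omega''$. There exist $\varpi$ with $0<v(\varpi)<\infty$ and a polynomial map $\Psi$ of the shape \eqref{shape} and of the given degree, where $x,u_{sl},c_\alpha$ are given modulo $\pi^N$ by integral digits, such that:
\begin{enumerate}[label=(\alph*)]
\item The polar digits of the coefficients of $H_j^b(\Psi)$ have valuation at least $t_jv(\varpi)$.
\item $v(\Delta)\leq(1+nN\varepsilon)v(\varpi)$.
\item The polar digits of $(G_l(\Psi(0))-[y_l])/\pi$ have valuation at least $2\rho\,v(\varpi)$.
\end{enumerate}

\textit{Returning to arcs.} This is a first-order statement with parameters in the finitely generated, trivially valued field $k(b,y)$. Fix a $k$-embedding of that field into $\Omega$. By quantifier elimination for algebraically closed valued fields \cite{Rob}, the statement holds in $\Omega'$. The witnesses lie in a finite extension of $\Omega(\zeta)$, whose completion is of the form $\Omega(\!(\zeta')\!)$. The conditions are open, so we may take all the digits in $\Omega[\zeta']$.

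Now substitute $\zeta'=\zeta^Q$, where $Q\geq p^N$ is a power of $p$. Every digit becomes $d(\zeta)^Q$ for some $d\in\Omega[\zeta]$, and $[d(\zeta)]^Q\equiv\widetilde d([\zeta])^Q\bmod\pi^N$ for any lift $\widetilde d\in A[z]$. We thus obtain $\Psi\in A[z][w]^n$ satisfying (a)--(c), where $\Lambda=v_\zeta(\varpi)$ is as large as we wish.

Let $C'$ be the cylinder of Lemma \ref{image}, with $D\geq N$ and $D\geq\Lambda\max t_j$. It contains $\Psi(0)$. By (a) and \eqref{digits}, we have $\phi(C')\geq(1-\varepsilon)\Lambda$. The colength in Lemma \ref{image} is at most the order of vanishing of $\Delta$, so (b) gives $a(C')\leq(1+nN\varepsilon)\Lambda$. Letting $\varepsilon\to0$ and $\Lambda\to\infty$, we get an optimal sequence, and (c) gives the required inequality.
\end{proof}

\section{Extremal boundaries}\label{extremal}
Let $f_1,\dots,f_r$ and $c$ be as in Theorem \ref{point}. Put
$$M=4n(c+1),\qquad N_i=d_iM+c,\qquad\eta=\frac1{4n}.$$

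\subsection{Choosing the boundary}
Call a normalized boundary \textit{admissible} if $f_i(\xi_\nu)\equiv0\bmod\pi^{N_i}$ for all $i$ and all its places $\nu$. Let $\Aa'\subseteq\Aa$ be the ring of perfect polynomials in the digits of index $<2M$. Its spectrum is a noetherian space of dimension $2nM$. Let $Z(\phi)\subseteq\Spec\Aa'$ be the closure of the set of images of the centers of all places of $\phi$. Put
$$\Pi(\phi)=\deg\phi+\eta\dim Z(\phi),$$
and let $\Pi_0$ be the infimum of $\Pi$ over admissible boundaries.

\begin{lem}\label{start}
Admissible boundaries exist, and $\Pi_0\leq(n-\frac14)M$.
\end{lem}
\begin{proof}
Consider the boundary
$$\phi_0(C)=\min\Bigl\{\ord_C(X_1/\pi),\ \tfrac1{d_1}\ord_C(f_1/\pi^{N_1}),\dots,\tfrac1{d_r}\ord_C(f_r/\pi^{N_r})\Bigr\},$$
of degree at most $1$. The first term ensures that $\phi_0(C)\leq a(C)$. The condition that all terms be at least $1$ is given by $1+\sum d_iN_i$ homogeneous equations. So $\lambda\phi_0$ is normalized for some $\lambda\leq1+\sum d_iN_i$, and it is admissible by \eqref{center}. Since $\sum d_i^2\leq n-1$, we have
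$$\lambda\leq(n-1)M+cn\leq(n-\tfrac34)M.$$
Finally, $\eta\dim Z(\lambda\phi_0)\leq M/2$.
\end{proof}

Among the admissible boundaries with $\Pi(\phi)<\Pi_0+\eta/4$, we fix one for which $Z=Z(\phi)$ is minimal under inclusion. Note that $\deg\phi<nM$.

Whenever we apply Lemma \ref{perturb} to an admissible boundary $\psi$, we include in $I$ the polar digits of the $f_i/\pi^{N_i}$ and finitely many equations for $Z(\psi)$. The new boundary $\psi'$ is then admissible, with $Z(\psi')\subseteq Z(\psi)$.

\begin{definition}
A form $G$ over $K$ is \textit{regular} if, for every perfect field $\kappa\supseteq k$ and every $x\in\W(\kappa)^n$ whose class modulo $\pi^{2M}$ lies in $Z$, the value $G(x)$ is integral and its residue depends only on that class.
\end{definition}
The residue then defines a function $\overline G$ on $Z$. Regular forms are closed under products and under $\Oo_K$-linear combinations in each degree.

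\begin{lem}\label{dichotomy}
Let $G$ be regular. If $G(\xi_\nu)\equiv0\bmod\pi$ for one place $\nu$ of $\phi$, then $\overline G=0$ on $Z$. Otherwise, $\overline G$ does not vanish identically on any irreducible component of $Z$.
\end{lem}
\begin{proof}
In the first case, apply Remark \ref{free} with $\beta$ so small that $\Pi(\phi')<\Pi_0+\eta/4$. Then $\overline G$ vanishes on $Z(\phi')$, and $Z(\phi')=Z$ by minimality. In the second case, $\overline G$ is non-zero on a dense subset of $Z$.
\end{proof}

\begin{lem}\label{robust}
Let $\G$ be a tuple of regular forms of degree $m$ such that the $\overline G_l$ are linearly independent over $k$. Then there is $\theta>0$ such that no cylinder satisfies \eqref{cheap} with $\beta=\eta/2m$.
\end{lem}
\begin{proof}
Otherwise, let $\phi'$ be given by Lemma \ref{perturb}. By Lemma \ref{descent}, there is a non-zero $b\in k^h$ such that $G_b/\pi$ is integral at some place of $\phi'$. Apply Remark \ref{free} to $\phi'$ and $G_b$, with $\beta=\eta/4m$. We get an admissible $\phi''$ with $\deg\phi''\leq\deg\phi+3\eta/4$, such that $\overline G_b$ vanishes on $Z(\phi'')\subseteq Z$. Since $\overline G_b\neq0$ on $Z$, Lemma \ref{dichotomy} gives $\dim Z(\phi'')<\dim Z$. Hence $\Pi(\phi'')\leq\Pi(\phi)-\eta/4<\Pi_0$, which is absurd.
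\end{proof}

Let $\G$ be a tuple of regular forms whose residues are not all zero on $Z$. Write $E(\G)\subseteq\PP^{h-1}_k$ for the closure of the residue of $\G(\xi_\nu)$, where $\nu$ is a place of $\phi$. Lemma \ref{dichotomy}, applied to the forms $\widetilde P(\G)$, shows that $E(\G)$ does not depend on $\nu$. By Abhyankar's inequality, $\dim E(\G)\leq n-1$.

Fix finitely many homogeneous generators $P$ of the ideal of $E(\G)$. By (C1), there is $t>0$ such that, along any optimal sequence and for large $i$,
\begin{equation}\label{contact}
\ord_{C_i}(G_l)\geq t_i,\qquad\ord_{C_i}(\widetilde P(\G)/\pi)\geq t_i,\qquad\text{where }t_i=\lceil t\,a(C_i)\rceil.
\end{equation}
In other words, for $x\in C_i$ the residual jet $\overline{\G}(x)$ is an $\Omega[z]/(z^{t_i})$-point of the affine cone over $E(\G)$.

\subsection{Bounding the number of sections}
\begin{prop}\label{sections}
Let $\G=(G_1,\dots,G_h)$ be as in Lemma \ref{robust}. Then $h<2\,(16n^2m)^{\dim E(\G)}$.
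\end{prop}
\begin{proof}
Put $E=E(\G)$, $s=\dim E$ and $\mu=16n^2m$, and suppose that $h\geq2\mu^s$. Let $\theta$ be as in Lemma \ref{robust}. Take $y$, $\rho$, an optimal sequence $(C_i)$ and arcs $x_i\in C_i$ from Proposition \ref{generic}. Write $a_i=a(C_i)$.

As $k$ is perfect, $E_\Omega$ is smooth at $y$. Choose linear forms $\ell_1,\dots,\ell_s$ over $\Omega$ such that the $\ell_j/Y_1$ are local parameters at $y$. Fix $0<\delta<\min\{\rho,t/\mu,\theta/n\}$ and put $\omega_i=\lceil\delta a_i\rceil$. For large $i$, the $s\omega_i$ homogeneous equations
$$\ell_j(\overline{\G}(x))\equiv0\bmod z^{\omega_i}\qquad(j=1,\dots,s)$$
on $C_i$ are satisfied by $x_i$. Let $C_i'$ be a component through $x_i$ of their zero set, so that $a(C_i')\leq a_i+s\omega_i$.

On a dense open subset of $C_i'$ containing $x_i$, the first coordinate of $\overline{\G}(x)$ is a unit. The value of the jet at $z=0$ maps this irreducible set into $E\cap\{\ell_1=\dots=\ell_s=0\}$. It takes $x_i$ to the isolated point $y$, so it is constant. For $x$ in this set, the jet is thus a local homomorphism $\Oo_{E_\Omega,y}\to\Omega[z]/(z^{t_i})$ which sends the maximal ideal into $(z^{\omega_i})$. Consequently, if the linear form $b\in\Omega^h$ vanishes to order at least $\mu$ on $E_\Omega$ at $y$, then $o_{C_i'}(b)\geq\mu\omega_i$.

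Such $b$ form a subspace of codimension at most $\mu^s\leq h/2$. Therefore $S_{\G}(C_i')\geq\mu\omega_i/2$, that is, $\beta S_{\G}(C'_i)\geq n\omega_i$ for $\beta=\eta/2m$. For large $i$ we also have $\theta\phi(C_i')\geq n\omega_i$, whereas
$$a(C_i')-\phi(C_i')\leq s\omega_i+o(a_i)<n\omega_i .$$
So $C_i'$ satisfies \eqref{cheap}, a contradiction.
\end{proof}

\subsection{Chains of rational curves}
\begin{prop}\label{chains}
Let $E=E(\G)$. Any two points of $E(\Omega)$ above the generic point of $E$ are joined by a chain of rational curves in $E_\Omega$.
\end{prop}
\begin{proof}
We may assume that $\overline G_1\neq0$. Call the two points $y$ and $y'$. All points above the generic point are conjugate under $\Aut(\Omega/k)$, so we may apply Proposition \ref{generic} with the point $y$. Cut the resulting cylinders by the $h-1$ equations which say that the residue of $\G(x(0))$ is a multiple of $y$, and take components through the given arcs. We get an optimal sequence $(C_i)$ on which the residue of $\G(x(0))$ is a multiple of $y$, non-zero on a dense open subset. Let $(C_i')$ be a conjugate sequence which does the same for $y'$.

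Let $C_i''$ be a fusion of $C_i$ and $C_i'$, constructed as in Lemma \ref{fusion}. Then $(C''_i)$ is optimal, so $\ord_{C_i''}(G_1/\pi)=o(a(C_i))$ by Lemma \ref{dichotomy} and (C2). Fix $i$ so large that \eqref{contact} holds and that $e=\ord_{C_i''}(G_1/\pi)$ satisfies
$$t_i>e,\qquad t_i>e\deg P\quad\text{for all generators }P .$$

Take $D'$ so large that $\pi^{D'}$ clears all denominators involved, and that the family $\Ff_{D'}$ from the proof of Lemma \ref{fusion} contains a point $(0,x_0)$ with $\ord_{x_0}(G_1/\pi)=e$. The set where $\tau\neq0$ and both $G_1(x(0))$ and $G_1(x([\tau]))$ are units is non-empty and open in the irreducible variety $\Ff_{D'}$. Choose an irreducible curve in $\Ff_{D'}$ through $(0,x_0)$ which meets this set, and a branch of the curve at $(0,x_0)$. Over $V=\bigcup_j\Omega[\![u^{1/j}]\!]$, with valuation $v$, this gives $\tau\in V$ with $0<v(\tau)<\infty$, and $x\in\W(V)[z]^n$ which specializes to $x_0$.

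By \eqref{contact}, the remainders of $G_l(x)$ and of $\widetilde P(\G(x))/\pi$ modulo $z^{t_i}(z-[\tau])^{t_i}$ are integral. Let $g_l\in V[z]$ be the reduction modulo $\pi$ of the remainder of $G_l(x)$, and let $g=(g_1,\dots,g_h)$. Then:
\begin{enumerate}[label=(\alph*)]
\item Each $P(g)$ is divisible by $z^{t_i}(z-\tau)^{t_i}$.
\item The coefficient of $z^e$ in $g_1$ is a unit of $V$.
\item $g(0)$ and $g(\tau)$ are non-zero multiples of $y$ and $y'$ respectively.
\end{enumerate}

For $\tau'\in\{0,\tau\}$ and rational $s\geq v(\tau)$, divide $g(\tau'+u^sz)$ by the largest possible power $u^\lambda$ and reduce modulo the maximal ideal of $V$. We get a non-zero $\gamma_{\tau',s}\in\Omega[z]^h$. By (b), we have $\lambda\leq es$. By (a), each $P(g(\tau'+u^sz))$ is divisible by $u^{t_is}$. Since $t_i>e\deg P$, it follows that $P(\gamma_{\tau',s})=0$. So $\gamma_{\tau',s}$ defines a morphism $\PP^1\to E_\Omega$, possibly constant.

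Write $g(\tau'+z)=\sum c_jz^j$ with $c_j\in V^h$. The terms of $\gamma_{\tau',s}$ come from the indices $j$ which minimize $v(c_j)+js$. The morphism takes $0$ and $\infty$ to the projective reductions of $c_j$ for the least and the greatest such $j$. Hence the curves attached to adjacent edges of the Newton polygon meet. For large $s$, the only such index is $j=0$, and by (c) the curve is the point $y$ or $y'$. So $y$ is joined by a chain to the image of $\gamma_{0,v(\tau)}$, and $y'$ to the image of $\gamma_{\tau,v(\tau)}$. These two maps differ by a translation of $z$, so their images coincide.
\end{proof}

\subsection{Rational points}
\begin{fact}[Theorem 5.13 and Corollary 5.15 \cite{dJ}]\label{dejong}
Let $E$ be an integral projective variety over a finite field $k$. There exist a smooth integral projective $k$-variety $Y'$, a finite group $\Gamma$ acting on it, and a dominant $\Gamma$-invariant morphism $Y'\to E$ such that $k(Y'/\Gamma)$ is finite and purely inseparable over $k(E)$.
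\end{fact}
Put $Y=Y'/\Gamma$. A power of the $q$-Frobenius embeds $k(Y)$ into $k(E)$ over $k$, so there is also a dominant rational map $E\dashrightarrow Y$.

\begin{prop}\label{rational}
The variety $E=E(\G)$ is geometrically integral, and every projective $k$-variety which receives a rational map from $E$ has a $k$-point.
\end{prop}
\begin{proof}
A rational map from $E$ to a projective space is given by forms $P_0,\dots,P_e$ over $k$ of the same positive degree. The closure of its image is the variety attached to the tuple of regular forms $\widetilde P_0(\G),\dots,\widetilde P_e(\G)$. So it is enough to show that every $E(\G)$ is geometrically integral and has a $k$-point.

Take $Y=Y'/\Gamma$ as above. By the previous paragraph, Proposition \ref{chains} applies to $Y$. Thus $Y$ is geometrically connected. Being normal, it is geometrically integral, and hence so is $E$.

We now follow Esnault \cite{Esn}. Two independent generic points of $Y$ are rationally equivalent. Specializing one of them, we see that the generic point is rationally equivalent to a point of $Y(\overline k)$. With rational coefficients, $CH_0$ of $Y$ is the $\Gamma$-invariant part of $CH_0$ of $Y'$ (Example 1.7.6 \cite{Ful}). The argument of Bloch-Srinivas \cite{BS}, applied on each component of $Y'_{\overline k}$, then gives a rational equivalence of $\Q$-cycles
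$$\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\operatorname{graph}(\gamma)\ \sim\ Y'\times\alpha+T$$
over $\overline k$. Here $\alpha$ is a zero-cycle and $T$ is supported on $D\times Y'$ for a divisor $D$, which we may take to be defined over $k$.

The left side acts on $\ell$-adic cohomology as the projector onto $H^i(Y'_{\overline k})^\Gamma=H^i(Y_{\overline k})$. For $i>0$, the cycle $Y'\times\alpha$ acts as zero. The action of $T$ factors through the Gysin map from $H^{i-2}(\widetilde D_{\overline k})(-1)$, where $\widetilde D$ is a smooth projective alteration of $D$. So for $i>0$, each Frobenius eigenvalue on $H^i(Y_{\overline k})$ is $q$ times an algebraic integer. The trace formula gives $|Y(k)|\equiv1\bmod q$. Since $Y$ maps to $E$, we get $E(k)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Let $\nu$ be a place of $\phi$ and $\Oo'=\W(\kappa_\nu)$. By Lemma \ref{nontrivial}, we have $\xi_\nu=\pi^e\xi$ with $\xi$ primitive and $e<M$. Since $N_i-d_ie\geq c$, admissibility gives $f_i(\xi)\equiv0\bmod\pi^c$.

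By Lemma \ref{dichotomy} and induction on $j$, the forms $X_l/\pi^j$ are regular for $j\leq e$. So every $x$ lying over $Z$ is divisible by $\pi^e$. Let $G$ be a form of degree $m$ over $\Oo_K$ and let $j\leq c$. For such $x$, the class of $\pi^{-em-j}G(x)$ modulo $\pi$ depends only on $x\bmod\pi^{e+j+1}$, and $e+j+1\leq2M$. A second induction on $j$, again using Lemma \ref{dichotomy}, shows that $\pi^{-em-j}G$ is regular whenever $\pi^{-j}G(\xi)$ is integral.

Hence, for $G_1,\dots,G_h$ as in the theorem, the forms $\pi^{-em}G_l$ are regular. Their values at $\xi_\nu$ are the $G_l(\xi)$. We conclude from Propositions \ref{sections} and \ref{rational}.
\end{proof}

\section{Uniform $C_2$ transfer}\label{transfer}

\subsection{Specializing the point}
We need two more ingredients. Recall that a valued field is \textit{defectless} if its henselization satisfies the fundamental equality $[F':F]=ef$ in all finite extensions.

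\begin{fact}[Theorem 1.1 \cite{Kuh}]\label{stability}
Let $F/\Kk$ be a finitely generated extension of valued fields whose transcendence degree equals that of the residue field extension. If $\Kk$ is defectless, then so is $F$.
\end{fact}

A field $\ell$ is \textit{large} if every smooth integral $\ell$-variety with an $\ell$-point has a Zariski dense set of them. Pseudofinite fields and fields with a non-trivial henselian valuation are large \cite{Pop}.

\begin{lem}\label{large}
Let $E$ be a projective variety over a finite field $k$ which has the properties in Theorem \ref{point}(ii). Then $E(\ell)$ is Zariski dense for every large field $\ell\supseteq k$.
\end{lem}
\begin{proof}
Take $Y'$ and $\Gamma$ from Fact \ref{dejong}. By assumption, $Y'/\Gamma$ has a $k$-point. So Frobenius moves some point of $Y'(\overline k)$ by an element of $\Gamma$. The corresponding twist of $Y'$ is a smooth $k$-variety which has a $k$-point and still maps to $E$. Its component through that point is geometrically integral and dominates $E$.
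\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n=1+\sum d_i^2$ and that the forms have integral coefficients. Suppose that there are counterexamples over extensions $L_j/K_j$ with $q_j^{[L_j:K_j]}\to\infty$. Let $\pi_j$ and $k_j$ be a uniformizer and the residue field of $K_j$. By compactness, there is $c_j\geq1$ such that the $j$-th system has no primitive zero modulo $\pi_j^{c_j}$ over $\Oo_{L_j}$. Let $\Oo_j'$ and $\xi_j$ be given by Theorem \ref{point} with $c=jc_j$.

Let $U$ be a non-principal ultrafilter on $\N$, and put $\pi=(\pi_j)$ and $\varpi=(\pi_j^{c_j})$. Form the ultraproducts of the rings $\Oo_{K_j}$, $\Oo'_j$ and $\Oo_{L_j}$, and divide each by the prime ideal $\bigcap_{i\in\N}(\varpi^i)$. We get henselian valuation rings, with fraction fields $\Kk$, $\Kk'$ and $\Ll$. The field $\Kk$ is a valued subfield of the other two. It has the same value group as $\Kk'$, and its residue field is $k_U=\prod k_j/U$.

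The field $\Kk$ is defectless. Indeed, $\prod K_j/U$ is defectless by \L o\'s, and every finite extension of $\Kk$ lifts to an extension of $\prod K_j/U$ of the same degree.

The limit system of forms over $\Kk$ has the primitive zero $\xi=(\xi_j)$ over $\Kk'$, and has no non-trivial zero over $\Ll$. Say the first coordinate of $\xi$ is a unit. Let $F\subseteq\Kk'$ be generated over $\Kk$ by the ratios of the coordinates of $\xi$, and let $\overline F$ be its residue field. Put
$$t=\operatorname{tr.deg}(F/\Kk),\qquad s=\operatorname{tr.deg}(\overline F/k_U)\leq t .$$

\textit{We have $s=t$.} Fix $m\geq1$. Let $R_m\subseteq\Kk'$ be the $\Kk$-span of the monomials of degree $m$ in $\xi$, and let $h=\dim R_m\geq\binom{m+t}{t}$.

By the theory of elementary divisors, the $\Oo_{K_j}$-module of integral forms of degree $m$ has a basis whose values at $\xi_j$ are either $0$ or of the form $\pi_j^{\gamma}e$, where the units $e$ have $k_j$-linearly independent residues. Pass to the ultraproduct. The basis elements for which $\pi^\gamma$ divides a power of $\varpi$ give elements $e_1,\dots,e_h$ forming a basis of $R_m$, and the other basis elements vanish at $\xi$. For almost all $j$, the $j$-th components of $e_1,\dots,e_h$ are values at $\xi_j$ of forms with coefficients in $\pi_j^{-jc_j}\Oo_{K_j}$. So Theorem \ref{point} applies to the closure $E_{m,j}\subseteq\PP^{h-1}_{k_j}$ of their residues.

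Let $E_m\subseteq\PP^{h-1}_{k_U}$ be the closure of $(\overline e_1:\dots:\overline e_h)$. In each degree, its ideal is the ultraproduct of the ideals of the $E_{m,j}$. The same holds after extending scalars to the $\overline k_j$ and their ultraproduct. By \L o\'s, $E_m$ is geometrically integral. Using finitely many generators of its ideal, we also get $\dim E_{m,j}\leq\dim E_m\leq s$ for almost all $j$. Thus
$$\binom{m+t}{t}\leq h<2\,(16n^2m)^s$$
for all $m$, which forces $s=t$.

It follows that $\overline F$ is finitely generated over $k_U$. Every element of $F$ is a ratio of two elements of some $R_m$, so $\overline F$ is the increasing union of the fields $k_U(E_m)$. Hence $\overline F=k_U(E)$, where $E=E_m$ for some large $m$.

\textit{Specializing the residue field.} Coarsen the valuation of $\Ll$ by the convex subgroup of values which are infinitesimal with respect to $v(\pi)$. The resulting henselian valuation $v'$ still extends the valuation of $\Kk$. Let $\ell\supseteq k_U$ be its residue field. We claim that $E(\ell)$ is Zariski dense.

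If $k_U$ is infinite, it is pseudofinite, and the claim follows from geometric integrality. Suppose that $k_U$ is finite. Then $[L_j:K_j]$ is unbounded along $U$. If the ramification indices are unbounded, then $\ell$ has a non-trivial henselian valuation. If they are bounded, then $\ell$ is pseudofinite. In both cases, $\ell$ is large. A rational map from $E$ to a projective $k_U$-variety gives, by \L o\'s, one from $E_{m,j}$ for almost all $j$. So $E$ has the properties in Theorem \ref{point}(ii), and Lemma \ref{large} proves the claim.

\textit{Lifting.} Replace $(\Ll,v')$ by a sufficiently saturated elementary extension. By the claim, $\overline F$ embeds into $\ell$ over $k_U$. Let $u_1,\dots,u_t\in F$ lift a separating transcendence basis of $\overline F/k_U$. The field $F_0=\Kk(u_1,\dots,u_t)$ carries the Gauss valuation. So lifting the images of the $\overline u_i$ to $\Ll$ gives an embedding of valued fields $F_0\to(\Ll,v')$, which extends to the henselization $F_0^h$.

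The finite extension $F^h/F_0^h$ has ramification index $1$ and a separable residue field extension. By Fact \ref{stability}, it is unramified. Hensel's Lemma therefore extends the embedding to $F^h$. The image of the point $\xi$ is a non-trivial zero of the system over $\Ll$, a contradiction.
\end{proof}

\subsection{Perfectoid fields}
\begin{fact}[Corollary 1.2.2 \cite{MB}]\label{greenberg}
Let $L$ be a complete valued field of rank $1$ and $X$ an $\Oo_L$-scheme of finite presentation. If $X$ has a point over $\Oo_L/(a)$ for every non-zero $a\in\Oo_L$, then $X(\Oo_L)\neq\emptyset$.
\end{fact}

\begin{proof}[Proof of Corollary \ref{untilts}]
For infinite algebraic extensions of $\Q_p$, this is immediate from Theorem \ref{main}. Let $L$ be an untilt, and assume that the forms have integral coefficients. The element $\varpi=t^\sharp$ comes with compatible $p$-power roots, and $W(\F_q)[\varpi^{1/p^\infty}]$ is dense in $\Oo_L$. Write $p=\varpi^eu$, with $0<e\in\N[1/p]$ and $u$ a unit.

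Fix $c\geq1$ and choose $u_0\in W(\F_q)[T^{1/p^\infty}]$ with $u_0(\varpi)\equiv u\bmod p^c$. For large $j$, the ring
$$\Oo_j=W(\F_q)[\![T^{1/p^j}]\!]/(p-T^eu_0)$$
is the ring of integers of a $p$-adic field of ramification index $ep^j$. Sending $T$ to $\varpi$ gives compatible local homomorphisms $\Oo_j\to\Oo_L/(p^c)$, whose images exhaust the target. So our forms, reduced modulo $p^c$, lift to some $\Oo_j$. By Theorem \ref{main}, the lifts have a primitive zero over $\Oo_{j'}$ for large $j'$. Hence the original forms have a primitive zero modulo $p^c$.

This holds for all $c$. Some coordinate is a unit for infinitely many $c$. We set it equal to $1$ and conclude from Fact \ref{greenberg}.
\end{proof}

\begin{rem}\label{sharp}
\begin{enumerate}[label=(\roman*)]
\item The reduced norm of a central division algebra of degree $d$ over $K$ is a form of degree $d$ in $d^2$ variables. It has no non-trivial zero over any extension of degree prime to $d$. Taking such forms in disjoint sets of variables, we see that Theorem \ref{main} fails for $n=\sum d_i^2$.
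\item No single extension $L/K$ works in all degrees. Let $L'$ be its Galois closure. By \cite{Ale}, there is an anisotropic form over $L'$ with $n>d^2$. Substituting it into itself repeatedly, we can make $n/d^2>[L':K]^2$. The product of the conjugates of the resulting form is then a form over $K$ in the $C_2$ range with no non-trivial zero over $L$.
\end{enumerate}
\end{rem}

When $L=K$ and the residue field is small, the field $\ell$ in the proof of Theorem \ref{main} is finite, and our argument gives nothing. Thus the following remains open for highly ramified fields with small residue field.

\begin{question}\label{open}
Given $d$, are all but finitely many $p$-adic fields $C_2(d)$?
\end{question}

\end{document}
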